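\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathptmx}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\tot}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{On the B\"acklund Transform of Circular Multiplicative Chaos and the Maximum Distribution of the 2D Gaussian Free Field in a Simply Connected Domain}
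\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The multiplicative chaos of the 2D gaussian free field in the unit disc is considered with a logarithmic potential and arbitrary continuous boundary data of finite energy. The law of its total mass is expressed exactly through two chaos measures of the free field on the unit circle, in the whole subcritical phase and at criticality. The formula is a rigorous form of the quantum B\"acklund transformation of Liouville theory. As an application, the limit law of the maximum of the discrete gaussian free field in any bounded simply connected domain is obtained from the Riemann map and the critical chaos on the circle, up to one lattice constant. The proof rests on a Baxter functional equation, a Lee--Yang theorem, and analyticity in the coupling constant.
\end{abstract}

\section{Introduction}
\noindent
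This paper is concerned with exact laws for the maximum of the 2D gaussian free field (GFF) and for the total mass of its multiplicative chaos. For the field restricted to a circle or an interval, such laws were predicted in \cite{FB} and \cite{FLDR}. Ostrovsky \cite{O} constructed the predicted distributions from Barnes beta factors and added the Morris integral distribution to the list. The laws of the total mass have since been proved in \cite{Remy}, \cite{RZ1}, \cite{RZ2}, and \cite{CN}; see \cite{PZ} and \cite{LNPZ} for the random matrix side.

The maximum over a planar domain is less well understood. It converges in law after centering \cite{BDZ}, and the limiting distribution function is the Laplace transform of the total mass of the critical chaos of the domain \cite{BL}. The exact formulas of Liouville conformal field theory, such as those of \cite{KRV} and \cite{ARS}, do not evaluate this mass. They concern fields with no boundary or with a free boundary, whereas a Dirichlet condition is not preserved by the Liouville change of coordinates. Indeed, the Riemann map turns zero boundary values on a domain into non-constant boundary values on the disc. The problem of the maximum in all simply connected domains is therefore the problem of computing the law of the mass as a functional of the boundary data. This functional is also, up to an explicit factor, the primary eigenfunction of the Liouville Hamiltonian \cite{GKRV}.

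Our theoretical contribution is a formula for this functional. Let $X$ be the zero boundary GFF in the disc $\D$, $\varphi$ a harmonic function, and $V$ the GFF on the circle. Up to an explicit normalization, the formula reads
\begin{equation}\label{informal}
\E\exp\Bigl(-\mu\int_\D |z|^{-\gamma\alpha}e^{\gamma(X+\varphi)}\Bigr)\ \propto\ \int_\R dc\,e^{(\alpha-Q)c}\,\E\exp\Bigl(-\frac{i}{2\pi}\oint V\,d\varphi-\sqrt{\frac{\mu}{\sin\frac{\pi\gamma^2}{4}}}\oint e^{\frac{\gamma\varphi}{2}}\cosh\frac{\gamma(V+c)}{2}\Bigr),
\end{equation}
where $Q=2/\gamma+\gamma/2$. The left-hand side involves a two-dimensional chaos. The right-hand side involves only the one-dimensional chaos of \cite{FB} and \cite{O}.

The exponent on the right is the generating function of the classical B\"acklund transformation between the Liouville field and a free field. The proposal that this transformation solves the quantum theory goes back to Braaten, Curtright, and Thorn \cite{BCT} and D'Hoker and Jackiw \cite{DJ}; see \cite{CG} for its form as a functional transform. We are not aware of a published proof. The closest rigorous result that we know in the literature is that of \cite{ARS}, where the area of the free boundary disc, given its boundary length, is shown to be inverse gamma.

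Our contribution to extreme value theory is the resulting formula for the limit law of the maximum of the discrete GFF in an arbitrary bounded simply connected domain.

The proof does not go through moments, of which only finitely many exist. For small $\gamma$ we show that both sides of \eqref{informal} solve the same Baxter equation, whose transfer operator is that of Bazhanov, Lukyanov, and Zamolodchikov \cite{BLZ}. A Lee--Yang theorem then removes the periodic ambiguity of the solution. Finally, both sides are shown to be real analytic in $\gamma$.

The paper is organized as follows. Section 2 recalls the known results that we use. Section 3 states the main theorem. Sections 4 and 5 apply it to the Liouville wave function and to the maximum. Section 6 contains the proofs, and Section 7 lists open questions.

\section{A Review of Multiplicative Chaos on the Disc and Circle}
\noindent
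Let $X$ and $V$ be the centered gaussian fields on $\D$ and on $\T=\R/2\pi\mathbb{Z}$ with covariances
\begin{equation}
\E[X(z)X(z')]=\log\Bigl|\frac{1-z\bar z'}{z-z'}\Bigr|,\qquad \E[V(\theta)V(\theta')]=-2\log|e^{i\theta}-e^{i\theta'}|.
\end{equation}
Throughout the paper $t=\gamma^2/4$, which is $1/\tau$ in the notation of \cite{O}. For $0<\gamma<2$ define the chaos measures
\begin{equation}
M_\gamma=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/2}e^{\gamma X_\varepsilon(z)}\,d^2z,\qquad L^\pm_\gamma=\lim_{\varepsilon\to0}e^{\pm\frac\gamma2V_\varepsilon(\theta)-\frac{\gamma^2}{8}\Var V_\varepsilon(\theta)}\,d\theta,
\end{equation}
where $X_\varepsilon$ is the circle average and $V_\varepsilon$ is a mollification. Both $L^+_\gamma$ and $L^-_\gamma$ are built from the same field. The mean density of $M_\gamma$ is $(1-|z|^2)^{2t}$. The mass of a non-empty open set has finite moments of all real orders less than $1/t$. We refer to \cite{BP}, \cite{RV}, and \cite{Sh} for these facts, for the Girsanov formula and Kahane's inequality, and for independence of the regularization. It is convenient to normalize
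\begin{equation}\label{norm}
\widehat M_\gamma\triangleq\frac{\Gamma(1-t)}{\pi\,\Gamma(t)}\,M_\gamma,\qquad \widehat L^\pm_\gamma\triangleq\frac{\Gamma(1-t)}{2\pi}\,L^\pm_\gamma .
\end{equation}

\begin{theorem}[Remy \cite{Remy}]\label{FBthm}
For $r>0$, $\E\bigl[\widehat L^\pm_\gamma(\T)^{-r}\bigr]=\Gamma(1+tr)$.
\end{theorem}

\begin{theorem}[Aru, Powell, Sep\'ulveda \cite{APS}; Powell \cite{Pow}]\label{crit}
As $\gamma\uparrow2$, the measures in \eqref{norm} converge weakly in probability, total masses included. The limits $\widehat M_2$ and $\widehat L_2^\pm$ are positive constant multiples of the critical chaos measures.
\end{theorem}

Let $D$ be a bounded simply connected domain. Let $D_N$ be the set of $x\in\mathbb{Z}^2$ such that $x/N$ is at $\ell^\infty$ distance more than $1/N$ from $D^c$. Let $h_N$ be the discrete GFF in $D_N$, whose covariance is the Green function of the simple random walk. Put
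\begin{equation}
m_N=\sqrt{2/\pi}\,\bigl(2\log N-\tfrac34\log\log N\bigr).
\end{equation}

\begin{theorem}[Bramson, Ding, Zeitouni \cite{BDZ}; Biskup, Louidor \cite{BL}]\label{BLthm}
There is a finite random measure $Z^D$ on $D$ such that
\begin{equation}
\lim_{N\to\infty}\PP\bigl[\max h_N\le m_N+y\bigr]=\E\exp\bigl(-e^{-\sqrt{2\pi}\,y}Z^D(D)\bigr).
\end{equation}
If $F$ maps $\D$ conformally onto $D$, then $Z^D$ has the law of the image of $c_*|F'|^4\widehat M_2$ under $F$. The constant $c_*>0$ does not depend on $D$. If $D'=F(r\D)$ with $r<1$, then the restriction of $Z^D$ to $D'$ has the law of $e^{\mathfrak h}Z^{D'}$, where $\mathfrak h$ is an independent centered gaussian harmonic function.
\end{theorem}

\section{The B\"acklund Transform of Circular Chaos}
\noindent
We call a real function $\varphi$ \emph{admissible} if it is continuous on $\overline\D$, harmonic in $\D$, and has finite energy. For such a function define
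\begin{equation}
\mathcal{E}(\varphi)\triangleq\frac1{4\pi}\int_\D|\nabla\varphi|^2\,d^2z,\qquad \omega\triangleq\frac1{2\pi}\int_\T V(\theta)\,d\varphi(e^{i\theta}).
\end{equation}
The second integral is defined by Fourier series. It is a gaussian variable of variance $2\mathcal{E}(\varphi)$. Given $\alpha<Q$, let
\begin{equation}
\nu\triangleq\frac2\gamma(Q-\alpha),\qquad \mathsf M\triangleq\int_\D|z|^{-\gamma\alpha}e^{\gamma\varphi}\,d\widehat M_\gamma,\qquad \mathsf L_\pm\triangleq\int_\T e^{\gamma\varphi/2}\,d\widehat L^\pm_\gamma .
\end{equation}
As usual, $K_\nu$ denotes the modified Bessel function of the second kind.

\begin{theorem}[B\"acklund Formula]\label{main}
Let $0<\gamma<2$ and $\alpha<Q$, or let $\gamma=2$ and $\alpha\le0$. For every admissible $\varphi$ and every $x>0$,
\begin{equation}\label{laplace}
\E\bigl[e^{-x\mathsf M}\bigr]=\frac{2\,e^{\mathcal{E}(\varphi)+\gamma\nu\varphi(0)/2}}{\Gamma(\nu)\,\Gamma(1+t\nu)}\ \E\Bigl[e^{-i\omega}\Bigl(\frac{x\,\mathsf L_+}{\mathsf L_-}\Bigr)^{\nu/2}K_\nu\bigl(2\sqrt{x\,\mathsf L_+\mathsf L_-}\bigr)\Bigr].
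\end{equation}
Equivalently, for $\Re r>0$,
\begin{equation}\label{mellin}
\E\bigl[\mathsf M^{-r}\bigr]=\frac{\Gamma(\nu+r)\,e^{\mathcal{E}(\varphi)+\gamma\nu\varphi(0)/2}}{\Gamma(\nu)\,\Gamma(1+t\nu)}\ \E\bigl[e^{-i\omega}\,\mathsf L_+^{-r}\,\mathsf L_-^{-r-\nu}\bigr].
\end{equation}
\end{theorem}

\begin{remark}
For $\gamma<2$ the condition $\alpha<Q$ is exactly the condition for $\mathsf M$ to be finite. The left-hand side of \eqref{laplace} is real, so $e^{-i\omega}$ may be replaced by $\cos\omega$.
\end{remark}

\section{Application to the Liouville Wave Function}
\noindent
We note two consequences. The first concerns the dependence on $\alpha$, which is the spectral parameter of the Liouville Hamiltonian.

\begin{corollary}[Reflection]\label{reflection}
Let $0<\gamma<2$, $x>0$, and let $\varphi$ be admissible. The function
\begin{equation}\label{even}
\nu\mapsto\Gamma(\nu)\,\Gamma(1+t\nu)\,\bigl(x\,e^{\gamma\varphi(0)}\bigr)^{-\nu/2}\,\E\bigl[e^{-x\mathsf M}\bigr],\qquad \nu>0,
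\end{equation}
extends to an even entire function.
\end{corollary}

The substitution $\nu\to-\nu$ is $\alpha\to2Q-\alpha$, and the ratio of the two prefactors gives the Liouville reflection coefficient. Continuation and reflection were obtained in \cite{GKRV} and \cite{BGKRV} by scattering theory, in weighted $L^2$ spaces of random boundary data. Here they hold for each individual admissible $\varphi$ and come from the symmetry $V\to-V$.

When $\varphi=0$ the phase disappears, and \eqref{mellin} becomes an identity in law. Recall from \cite{O} that the Barnes beta distribution $\beta_{1,0}(1,\nu)$ has Mellin transform $\Gamma(\nu+r)/\Gamma(\nu)$.

\begin{corollary}[Factorization]\label{factor}
Let $\varphi=0$, and weight the law of $V$ by the probability density $\mathsf L_-^{-\nu}/\Gamma(1+t\nu)$. Then, with the last factor independent of $V$,
\begin{equation}
\mathsf M\overset{{\rm in\,law}}{=}\mathsf L_+\,\mathsf L_-\ \beta_{1,0}^{-1}(1,\nu).
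\end{equation}
\end{corollary}

\section{Maximum Distribution of the Gaussian Free Field in a Simply Connected Domain}
\noindent
Let $F$ be a conformal map of $\D$ such that $\log|F'|$ is admissible. This holds, for example, if $F(\D)$ is bounded by a $C^2$ Jordan curve. Define
\begin{equation}
\mathsf L_\pm=\int_\T|F'|^2\,d\widehat L_2^\pm,\qquad \omega=\frac1\pi\int_\T V\,d\log|F'|,
\end{equation}
and, for $x>0$,
\begin{equation}\label{PF}
\mathfrak P(x\,|\,F)\triangleq|F'(0)|^4\exp\Bigl(\frac1\pi\int_\D\Bigl|\frac{F''}{F'}\Bigr|^2d^2z\Bigr)\ \E\Bigl[\cos(\omega)\,\frac{x\,\mathsf L_+}{\mathsf L_-}\,K_2\bigl(2\sqrt{x\,\mathsf L_+\mathsf L_-}\bigr)\Bigr].
\end{equation}

\begin{theorem}[Maximum of the GFF]\label{max}
Let $F$ map $\D$ conformally onto a bounded domain $D$, and let $x=c_*e^{-\sqrt{2\pi}\,y}$. If $\log|F'|$ is admissible, then
\begin{equation}
\lim_{N\to\infty}\PP\bigl[\max h_N\le m_N+y\bigr]=\mathfrak P(x\,|\,F).
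\end{equation}
Without any assumption on the boundary, and in particular for the square, the limit equals $\lim_{r\uparrow1}\mathfrak P(x\,|\,F_r)$, where $F_r(z)=F(rz)$.
\end{theorem}

\begin{remark}
The corresponding distribution function on the circle is $2\sqrt x\,K_1(2\sqrt x)$, see \cite{FB}. In the plane a Bessel function appears again, with a random argument built from the circular chaos. The constant $c_*$ only shifts the law, and we do not determine it.
\end{remark}

\section{Proofs}
\noindent
Lemmas \ref{TQ}--\ref{small} identify the Taylor coefficients in $\varphi$ of the two sides of \eqref{laplace} for small $\gamma$ and large $\nu$. Lemma \ref{analytic} is used to remove these restrictions. The results of Sections 3--5 are deduced at the end.

We use the unnormalized measures, and we write $L(\chi)$ for $\int\chi\,dL$. Put
\begin{equation}
p=\frac{t\nu}{2},\qquad q=e^{i\pi t},\qquad \lambda=\frac{\mu}{4\sin\pi t},\qquad \varkappa=\mu\sin\pi t,\qquad S(u)=2\sin\frac u2 .
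\end{equation}
Write $z=e^{iw}$, where $w=x+iy$ lies on the half-cylinder $\mathbb H=\T\times(0,\infty)$. The covariance of $X$ becomes $G(w,w')=\log|S(w-\bar w')/S(w-w')|$. The measure $|z|^{-\gamma\alpha}M_\gamma$ becomes a measure $\mathcal M$, equal to $e^{-4py}$ times the chaos measure of $\mathbb H$. Its mean density is $\varrho(w)=e^{-4py}(2\sinh y)^{2t}$.

For $f(u)=\sum_{n\ne0}f_ne^{inu}$ and $g(u)=\sum_{n\neq0}g_ne^{inu}$ define
\begin{align}
\U(\mu\,|\,f,g)&=\E\exp\Bigl(-\mu\int_{\mathbb H}e^{f(w)+g(\bar w)}\,d\mathcal M\Bigr),\label{Udef}\\
\B(\mu\,|\,f,g)&=\frac1{\mathcal N(\nu)}\int_\R e^{-\nu c}\,\E\exp\bigl(-\lambda e^{c}L^+_\gamma(e^f)-e^{-c}L^-_\gamma(e^g)\bigr)\,dc,\label{Bdef}
\end{align}
where $\mathcal N(\nu)=\Gamma(\nu)\,\E[L^-_\gamma(\T)^{-\nu}]$. Our goal is to show that $\U=\B$ when $f$ has only positive modes, $g$ has only negative modes, and both are small.

The other modes are needed along the way. They are unbounded on $\mathbb H$, so we treat them at the level of Taylor coefficients. Let $\U_H$ be \eqref{Udef} with the integral restricted to $y<H$. By rotation invariance, the indices of any monomial in the Taylor series of $\U_H$ or $\B$ in the variables $f_n,g_n$ add up to zero. The sum of the positive indices is called the \emph{level} of the monomial. Let $\mathcal P_K$ be the space of such series modulo monomials of level greater than $K$. It is finite-dimensional, and its monomials have degree at most $2K$.

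For small $t$ and large $p$, depending on $K$, the variable $\int e^{2Ky}d\mathcal M$ has $2K$ finite moments. The image of $\U_H$ in $\mathcal P_K$ then converges as $H\to\infty$. We denote the limit by $\U(\mu)$, and the image of $\B$ by $\B(\mu)$. Both are holomorphic for $\Re\mu>0$. Let $\Phi(\mu)=\U(\mu\,|\,0,0)$. Since $G\ge0$, Pitt's inequality \cite{Pitt} gives
\begin{equation}\label{Ubound}
\|\U(\mu)\|\le C(1+|\mu|)^{2K}\,\Phi(\Re\mu).
\end{equation}

Next we define the transfer operator. Let $\Sigma_n$ be the set of functions $\sigma:\T\to\{\pm1\}$ with $2n$ jumps $0<\theta_1<\dots<\theta_{2n}<2\pi$. It carries the Lebesgue measure $d\sigma$ in the $\theta_j$, of total mass $2(2\pi)^{2n}/(2n)!$. Let $e_j=1$ at an upward jump and $e_j=-1$ at a downward jump. The mean of $\sigma$ is $\bar\sigma=\sigma(0)-\pi^{-1}\sum e_j\theta_j$. Put
\begin{equation}
\Xi=\prod_{j<l}|S(\theta_l-\theta_j)|^{-e_je_l}.
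\end{equation}
Grouping consecutive jumps in pairs and using Ptolemy's theorem, we get $\Xi\le2^n$. For $h>0$ let $u_j=\theta_j+ih$, $P_k=\sum_je_je^{iku_j}$, and
\begin{equation}\label{phi}
\phi(u)=-2t\sum_je_j\log\bigl(1-e^{i(u_j-u)}\bigr)=2t\sum_{k\ge1}\frac{P_k}{k}e^{-iku},\qquad \Im u<h.
\end{equation}
The boundary values satisfy $\Im\phi(x+ih)=\pi t(\bar\sigma-\sigma(x))$. Hence
\begin{equation}\label{phibound}
|\Im\phi|\le2\pi t,\qquad |\Re\phi(u)|\le Ct\Bigl(1+\log_+\frac1{h-\Im u}\Bigr).
\end{equation}
For $\Psi=\B$, or for $\Psi=\U_H$ and $h\ge H$, define
\begin{equation}\label{Tn}
(T_n\Psi)(f,g)=\int_{\Sigma_n}e^{-2\pi ip\bar\sigma}\,\Xi^{2t}\exp\Bigl(\sum_{e_j=1}f(u_j)+\sum_{e_j=-1}g(u_j)\Bigr)\Psi(f+\phi,g-\phi)\,d\sigma .
\end{equation}
The integrand is holomorphic under a common translation of the $u_j$, so the integral does not depend on $h$.

Taking $h$ large and expanding, we see that $T_n$ acts on Taylor series by the same formula. This action preserves the sum of the indices, because we integrate over rotations. It does not lower the level, because only negative modes are shifted. Thus $T_n$ acts on $\mathcal P_K$, with norm at most $C^{n+1}/(2n)!$ for some $C=C(K,p)$. It follows that $T(\mu)=\sum_{n\ge0}(-\varkappa)^nT_n$ is an entire matrix function.

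\begin{lemma}[Main lemma]\label{TQ}
For each $K$ there are $t_K>0$ and $p_K$ such that, for $t<t_K$ and $p>p_K$, both $\Psi=\U$ and $\Psi=\B$ satisfy in $\mathcal P_K$
\begin{equation}\label{baxter}
e^{-2\pi ip}\,\Psi(q^2\mu)+e^{2\pi ip}\,\Psi(q^{-2}\mu)=T(\mu)\Psi(\mu),\qquad |\arg\mu|<\pi/4 .
\end{equation}
\end{lemma}

By analytic continuation it suffices to treat $0<\mu\le1$.

\begin{proof}[Proof of Lemma \ref{TQ} for $\B$]
Let $f,g$ be small trigonometric polynomials, and let $h\downarrow0$ in \eqref{Tn}. Dominated convergence applies, since $|\B(\mu\,|\,f+\phi,g-\phi)|\le C\,\E[L^-_\gamma(|e^{-\phi}|)^{-\nu}]$ is bounded for fixed $n$. In the limit
\[
e^{\phi}=q^{\bar\sigma-\sigma}\prod_j|S(\cdot-\theta_j)|^{-2te_j}.
\]
The shift $c\to c-i\pi t\bar\sigma$ in \eqref{Bdef} removes $q^{\bar\sigma}$ and cancels $e^{-2\pi ip\bar\sigma}$. By Girsanov's formula, the factor $\Xi^{2t}$ and the real multiplier together amount to inserting $L^+_\gamma(d\theta_j)$ at the upward jumps and $L^-_\gamma(d\theta_j)$ at the downward jumps.

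Introduce the non-atomic complex measures $\mathfrak a=\lambda e^{c+f}L^+_\gamma$ and $\mathfrak b=e^{-c+g}L^-_\gamma$. Since $-\varkappa=(q-q^{-1})^2\lambda$, the sum $\sum(-\varkappa)^nT_n\B$ is obtained by applying $\mathcal N^{-1}\int dc\,e^{-\nu c}\,\E$ to
\begin{equation}\label{dyson}
\sum_{n\ge0}(q-q^{-1})^{2n}\int_{\Sigma_n}e^{-\mathfrak a(q^{-\sigma})-\mathfrak b(q^{\sigma})}\prod_{e_j=1}\mathfrak a(d\theta_j)\prod_{e_j=-1}\mathfrak b(d\theta_j).
\end{equation}
For small $t$ the series of absolute values is at most $2\exp(-\frac12(|\mathfrak a|+|\mathfrak b|)(\T))$. This justifies the exchange of sum and integrals, uniformly in small $f,g$.

The series \eqref{dyson} is the expansion, in the off-diagonal entries, of the trace of the monodromy of
\[
dY=-Y\left[\begin{pmatrix}q^{-1}&0\\ q-q^{-1}&q\end{pmatrix}d\mathfrak a+\begin{pmatrix}q&q-q^{-1}\\0&q^{-1}\end{pmatrix}d\mathfrak b\right].
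\]
As in the argument of Pasquier and Gaudin \cite{PG} for the Toda chain, this system can be made triangular. Both matrices have the eigenvector $(1,-1)^T$ with eigenvalue $q^{-1}$, and their other eigenvalue is $q$. Hence \eqref{dyson} equals
\[
e^{-q(\mathfrak a+\mathfrak b)(\T)}+e^{-q^{-1}(\mathfrak a+\mathfrak b)(\T)}.
\]
The shifts $c\to c\pm i\pi t$ now give the left-hand side of \eqref{baxter}.
\end{proof}

For $\U$ we interpolate between the two sides of \eqref{baxter} by moving a line of charges through the cylinder. This is a probabilistic form of the flatness of the Lax connection of the Liouville equation.

Fix $H$ and assume $|f|,|g|\le1/10$ on $|\Im u|\le H$. Let $W(w)=e^{f(w)+g(\bar w)}$ for $y\le H$, and $W=1$ for $y>H$. Put
\begin{equation}
\mathcal F(\Theta)=\E\exp\Bigl(-\mu\int\Theta\,W\,d\mathcal M\Bigr).
\end{equation}
Give each jump of $\sigma$ a label $\eta_j=\pm1$, called upper or lower, with every upward jump upper. Let $\Sigma_{m,k}$ be the set of labelled configurations with $m$ upper and $k$ lower downward jumps. For $0<h\le H$ place the charge $e_j$ at $u_j=\theta_j+i\eta_jh$. Using principal branches, define
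\begin{equation}\label{Pi}
\Pi=e^{-2\pi ip\bar\sigma-4pkh}\prod_{j<l}S(u_l-u_j)^{-2te_je_l}\exp\Bigl(\sum_{e_j=1}f(u_j)+\sum_{e_j=-1}g(u_j)\Bigr).
\end{equation}
The first factor equals $\exp(2ip\sum e_ju_j-2\pi ip\sigma(0))$, so $\Pi$ is holomorphic in the $u_j$.

Let $\Lambda(v)=-iv/2+\log(1-e^{iv})$ for $\Im v>0$, and let $\Lambda(-v)=\Lambda(v)$. Define
\begin{equation}\label{Theta}
\log\Theta(w)=-2t\sum_je_j\bigl[\Lambda(w-u_j)-\Lambda(\bar w-u_j)\bigr]+2\pi it\,\sigma(0)\,{\bf 1}_{y>h}.
\end{equation}
We have $\Re\Lambda=\log|S|$, and $\Im\Lambda(x\pm i0)=\mp\frac\pi2\sgn x$ for $|x|<2\pi$. Writing $\mathsf P$ for the Poisson semigroup on $\T$, we obtain
\begin{equation}\label{Theta2}
\log|\Theta|=2t\sum_je_j\eta_j\,G(w,\theta_j+ih),\qquad \arg\Theta=\pi t\bigl(\mathsf P_{y+h}\sigma+\sgn(y-h)\,\mathsf P_{|y-h|}\sigma\bigr)(x).
\end{equation}
In particular $|\arg\Theta|\le2\pi t$, however many charges there are. For small $t$ we may therefore define
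\begin{equation}
\CC=\Pi\,\mathcal F(\Theta).
\end{equation}
By \eqref{Pi}, \eqref{Theta2}, and $S(2\pi-u)=S(u)$, this does not depend on the choice of origin on $\T$.

At $w=x+ih$ we have $\Theta(w\pm i0)=q^{\pm\sigma(x)}\Theta_0(x)$, which defines $\Theta_0$. Add an upward jump and a lower downward jump near $x$, and let both tend to $x$. We claim that $\CC$ tends to
\begin{equation}\label{collision}
\CC^x=\Pi\,\Theta_0(x)\,W(w)\varrho(w)\,\mathcal F\bigl(\Theta\,e^{4tG(w,\cdot)}\bigr).
\end{equation}
Only the phase needs to be checked. On the real axis define $\Lambda$ as the mean of its two boundary values. For $0<|\Re v|<2\pi$, the principal logarithm of $S(v\sgn\Re v)$ is $\Lambda(v)+\frac{i\pi}2\sgn\Re v\,\sgn\Im v$. Hence the factors of \eqref{Pi} that join a new charge to an old one multiply to $q^{-\sigma(x)}\Theta_0(x)$. The upward jump comes first exactly when $\sigma(x)=-1$, so the factor that joins the two new charges is $q^{\sigma(x)}(2\sinh h)^{2t}$. This proves \eqref{collision}.

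We call the jumps \emph{sites}. In $\CC^x$ we count $x$ as one more site, called double. If there are $N\ge1$ sites, let $\ell_i$ be the gap between sites $i$ and $i+1$, with cyclic indices, and put
\begin{equation}
\rho_i=\max(\ell_{i-1},\ell_i,\ell_{i+1}),\qquad d_i=\min(\ell_{i-1},\ell_i),\qquad \Upsilon=\prod_{i=1}^N\rho_i^{-5/6}d_i^{-1/6}.
\end{equation}

\begin{lemma}[Screening]\label{screen}
There are absolute constants $t_0>0$ and $C$, and a constant $C_p$ depending only on $p$, such that for $t<t_0$, $p\ge1$, and $0<\mu\le1$,
\begin{equation}\label{screenbound}
|\CC|\le C_p\,C^N\mu^{-k}e^{-ph{\bf 1}_{k\ge1}}\,\Upsilon,\qquad |\CC^x|\le C_p\,C^N\mu^{-k-1}\,\Upsilon/\rho_x .
\end{equation}
Here $\rho_x$ is the value of $\rho_i$ at the double site. Moreover, for every $j$, the integral of $\Upsilon/\max(\ell_j,\ell_{j+1})$ over the ordered positions of the sites is at most $C^N$.
\end{lemma}

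\begin{proof}
The idea is that the damping in $\mathcal F$ supplies charges that make each of the lines $y=\pm h$ neutral.

\emph{Step 1: screening charges.} Cut every gap into thirds, and give one third of $\ell_i$ to each of the sites $i-1,i,i+1$. Above the longest third owned by site $i$, put a disc of radius $\rho_i/6$ whose center $c_i$ has height $h+\rho_i$. These discs are disjoint. Let $\mathfrak n_i$ be the uniform probability on the boundary of the $i$th disc, and $\bar{\mathfrak n}_i$ its mirror image. Let $a_i=1/2$ at each lower jump and at the upward jump preceding it, $a_i=1$ at the double site, and $a_i=0$ otherwise.

The functional $\mathfrak h\mapsto\E\exp(-\int_{\D/2}e^{\mathfrak h}dM_\gamma)$ is rotation invariant. It is also log-concave, by Pr\'ekopa's theorem applied to finite-dimensional approximations. For harmonic $\mathfrak h$ it is therefore at most its value at the constant $\mathfrak h(0)$. For $0\le a\le1$ we have $e^{-x}\le x^{-a}$, so this value is at most $Ce^{-a\mathfrak h(0)}$. The constant is uniform in small $t$ by Kahane's inequality.

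We have $\Re(\Theta W)\ge|\Theta|/3$. Apply the Markov property of $X$ in the discs, followed by the last bound. This gives
\[
|\mathcal F(\Theta)|\le C^N\prod_i\bigl(\mu\rho_i^{2+2t}|\Theta(c_i)|e^{-4p\Im c_i}\bigr)^{-a_i}\ \E\exp\Bigl(-\gamma\sum_ia_iX(\mathfrak n_i)\Bigr).
\]
Let $\mathfrak q=\sum e_j\delta_{u_j}-\sum a_i(\mathfrak n_i-\bar{\mathfrak n}_i)$, where a double site carries both of its charges. Let $\mathcal I$ denote energy for the kernel $-\log|S(u-u')|$ on the full cylinder, and let $\mathcal I'$ be the same with the self-energies of point charges omitted. Evaluating the gaussian expectation and multiplying by $|\Pi|$, we find that $|\CC|$, or $|\CC^x|$, is at most
\begin{equation}\label{energy}
C^N\prod_i(\mu\rho_i^{2+2t})^{-a_i}\exp\Bigl(t\,\mathcal I'(\mathfrak q)-2p\int\Im u\,d\mathfrak q\Bigr).
\end{equation}
The height $h$ cancels in the last integral, whose absolute value is $2\sum a_i\rho_i\le12\pi$.

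\emph{Step 2: the energy.} As in Onsager's inequality, spread each point charge at site $i$ over a circle of radius $d_i/4$, and call the result $\tilde{\mathfrak q}$. All the circles bound disjoint discs, except possibly the two at the double site, whose charges are opposite. By the mean value property and subharmonicity of $\log|S|$,
\[
\mathcal I'(\mathfrak q)\le\mathcal I(\tilde{\mathfrak q})+\sum_in_i\log d_i,
\]
where $n_i\in\{1,2\}$ is the number of point charges at site $i$.

By the choice of the $a_i$, the part of $\tilde{\mathfrak q}$ attached to either line is a sum of dipoles of bounded strength. Each dipole joins a site to its disc or to a neighboring site. We have $\mathcal I(\tilde{\mathfrak q})\le2\pi\int|\mathbf v|^2$ for every compactly supported vector field with divergence $\tilde{\mathfrak q}$. For a dipole of length $R$, spread both charges radially to radius $R$, and then move one onto the other by a field of size $O(1/R)$. For either line this gives a field bounded by $C\sum_ib_i$, where
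\[
b_i(u)=\frac{{\bf 1}\{|u-v_i|\le C\rho_i\}}{|u-v_i|+d_i}
\]
and $v_i$ is the position of site $i$ on that line.

If $b_i(u)\in[1/2R,1/R]$, then $|u-v_i|\le2R$ and $\rho_i\ge R/(C+1)$. For given $u$ and $R$ only boundedly many sites have both properties. Summing over dyadic $R$ gives $\sum b_i\le C\max b_i$. Therefore
\[
\mathcal I(\tilde{\mathfrak q})\le C\sum_i\int b_i^2\le C\sum_i\bigl(1+\log(\rho_i/d_i)\bigr).
\]
Since $2a_i\le n_i$ and $d_i\le\rho_i\le2\pi$, the bound \eqref{energy} is at most
\[
C_pC^N\mu^{-\sum a_i}\prod_i\rho_i^{-n_i}(\rho_i/d_i)^{Ct}.
\]
For $Ct\le1/6$ this is \eqref{screenbound} without the factor $e^{-ph}$.

If $k\ge1$, replace one $a_i=1/2$ by $0$. This adds $\mathfrak q'=(\mathfrak n_i-\bar{\mathfrak n}_i)/2$ to $\mathfrak q$. We have $\mathcal I(\tilde{\mathfrak q}+\mathfrak q')\le2\mathcal I(\tilde{\mathfrak q})+2\mathcal I(\mathfrak q')$ and $2\mathcal I(\mathfrak q')\le h-\log\rho_i+C$. After a change of constants, the bound gains the factor $\mu^{1/2}\rho_ie^{-(2p-t)h}\le2\pi e^{-ph}$.

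\emph{Step 3: integration.} Let $\ell_*$ be the largest gap. For $s<\ell_*$, split the gaps shorter than $s$ into maximal cyclic runs. The logarithm of $\ell_*\Upsilon\prod\ell_i/\max(\ell_j,\ell_{j+1})$ is the integral against $ds/s$ of a sum over these runs. A run of length $l$ contributes at most
\[
-l+\tfrac56(l-2)_++\tfrac16(l+1)+{\bf 1}_{l\ge2}\le-\tfrac12 .
\]
The integral of the number of runs is $\frac12\sum|\log(\ell_i/\ell_{i+1})|$. Thus
\[
\frac{\Upsilon}{\max(\ell_j,\ell_{j+1})}\le\frac1{\ell_*}\prod_i\frac1{\ell_i}\,e^{-\frac14|\log(\ell_i/\ell_{i+1})|}.
\]
Fix the index of the largest gap, which lies in $[2\pi/N,2\pi]$. Integrating the other gaps successively in the variables $\log\ell_i$ gives the bound $C^N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{TQ} for $\U$]
On multipliers with $\Re(\Theta W)\ge0$ the functional $\mathcal F$ is Lipschitz for the $L^1(\varrho)$ norm. By Girsanov's formula its derivative has density $-\mu W\varrho(w)\,\mathcal F(\Theta e^{4tG(w,\cdot)})$. The last factor is bounded by $1$, and for $t<1/4$ it is continuous in $w$ and in $\Theta\in L^2(\varrho)$.

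Off the line $y=h$, the function $\Theta$ is holomorphic in the $u_j$. Its derivatives have integrable singularities of order $1+2t$. On the line it jumps by $2i\sin(\pi t)\,\sigma\,\Theta_0$. Using \eqref{collision}, we obtain for $0<h<H$ and distinct jumps
\begin{equation}\label{flat}
\partial_h\CC=i\sum_j\eta_j\,\partial_{\theta_j}\CC+2i\varkappa\int_\T\sigma(x)\,\CC^x\,dx .
\end{equation}
Let
\[
I_{m,k}(h)=\int_{\Sigma_{m,k}}\CC\,d\sigma,\qquad J_{m,k}(h)=\int_{\Sigma_{m,k}}\int_\T\sigma(x)\,\CC^x\,dx\,d\sigma,\qquad J_{m,-1}=0 .
\]
Integrate \eqref{flat} over $\Sigma_{m,k}$ against a smooth cutoff that vanishes when some $\ell_j+\ell_{j+1}<\delta$ and equals $1$ when all these sums exceed $2\delta$. By Lemma \ref{screen}, the terms containing derivatives of the cutoff vanish as $\delta\to0$.

On the support of the cutoff, $\CC$ is continuous up to the faces $\theta_j=\theta_{j+1}$. Such a face contributes $i(\eta_j-\eta_{j+1})\CC$. This is zero unless an upward jump meets a lower jump, in which case it is $-2i\sigma(x)\CC^x$. Consequently, in the sense of distributions in $h$,
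\begin{equation}
I_{m,k}'=-2i\,J_{m,k-1}+2i\varkappa\,J_{m,k}.
\end{equation}
Since $\varkappa\le\pi t\mu$, Lemma \ref{screen} shows that for small $t$ the series
\[
I(h)=\sum_{m,k\ge0}(-\varkappa)^m\varkappa^k\,I_{m,k}(h)
\]
converges uniformly, and so does the series of derivatives. The latter telescopes to zero. Hence $I(0+)=I(H)$.

As $h\to0$, the limit of $\CC$ does not depend on the labels. The terms with $m+k\ge1$ therefore cancel. The two constant configurations give $\sum_\pm e^{\mp2\pi ip}\mathcal F(q^{\pm2})$.

At $h=H$, the terms with $k\ge1$ add up to $O(e^{-pH})$. For $k=0$ we have $\Theta(w)=e^{\phi(w)-\phi(\bar w)}$ below the line. Above the line, $|\Theta|$ is the modulus of the same expression, with $w$ in $\phi(w)$ replaced by its reflection in the line. By \eqref{phibound}, deleting the region $y>H$ changes $\mathcal F$ by $O(e^{-pH})$ at either end of the interpolation. We conclude that
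\begin{equation}
\sum_\pm e^{\mp2\pi ip}\,\U_H(q^{\pm2}\mu\,|\,f,g)=\sum_{n\ge0}(-\varkappa)^n(T_n\U_H)(\mu\,|\,f,g)+O(e^{-pH}).
\end{equation}
This holds uniformly on the polydisc $|f_n|,|g_n|\le e^{-KH}/20K$, $0<|n|\le K$. By Cauchy's estimates the error in $\mathcal P_K$ is $O(e^{(2K^2-p)H})$. It remains to take $p>2K^2$ and let $H\to\infty$.
\end{proof}

Solutions of \eqref{baxter} can be multiplied by functions of $\mu^{1/t}$. The next lemma is used to exclude such factors. Its proof runs the complex Langevin dynamics of Parisi \cite{Par}; see \cite{SW} for a related maximum principle in the complex domain.

\begin{lemma}[Absence of zeros]\label{LY}
Let $A$ be a real symmetric matrix with non-positive off-diagonal entries and non-negative row sums, and let $j$ be a real vector. Put
\[
\mathcal H(x)=\tfrac12\,x\cdot Ax-j\cdot x+\sum_i\bigl(e^{a_i+x_i}+e^{b_i-x_i}\bigr),\qquad Z=\int e^{-\mathcal H(x)}\,dx .
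\]
In the tube $|\Im a_i|,|\Im b_i|<\pi/4$ we have $Z\ne0$, and $m_i=\partial_{j_i}\log Z$ satisfies $|\Im m_i|\le\pi/4$. If $A$ is positive definite, the same holds with the terms $e^{b_i-x_i}$ omitted.
\end{lemma}

\begin{proof}
Solve $dx=-\nabla\mathcal H(x)\,ds+\sqrt2\,dB$, $x(0)=0$, with a real Brownian motion $B$ and complex $a,b$. The vector $y=\Im x$ satisfies
\[
\dot y_i=-(Ay)_i-|e^{a_i+x_i}|\sin(y_i+\Im a_i)-|e^{b_i-x_i}|\sin(y_i-\Im b_i).
\]
On the faces of the cube $|y_i|\le\pi/4$ this field points inward, so $y$ stays in the cube. Both exponentials then have positive real part, so they push $\Re x$ inward and there is no explosion.

Thus $x(s)$ is holomorphic in the tube and has bounded imaginary part. By the Borel--Carath\'eodory inequality it stays within a locally bounded distance of its value at a fixed real parameter. For real parameters $\mathcal H$ is uniformly convex, so $\E\,x_i(s)\to m_i$ as $s\to\infty$. By Vitali's theorem, $m_i$ extends holomorphically to the tube with $|\Im m_i|\le\pi/4$. The extension is locally bounded in $j$.

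The identity $\partial_{j_i}Z=m_iZ$ persists in the tube. If $Z$ vanished for one $j$, it would vanish for all real $j$. This contradicts the uniqueness of the Laplace transform.
\end{proof}

We apply the lemma to two lattice approximations. In the disc we take $x$ to be $\gamma$ times the discrete GFF, normalized to converge to $X$. On the circle we approximate $x=\gamma V/2+c$ on $N$ equally spaced points, with $N$ odd, $j_i=-\nu/N$, and
\begin{equation}\label{lattice}
x\cdot Ax=\frac1t\sum_{|n|<N/2}\frac N\pi\Bigl|\sin\frac{\pi n}N\Bigr|\,|\hat x_n|^2 .
\end{equation}
This matrix is a multiple of the square root of the discrete Laplacian, so it has the required signs.

In both cases the covariances converge off the diagonal and exceed the limiting ones by at most a constant. For small $t$ the lattice chaos measures are bounded in $L^2$ and converge in law jointly with the fields \cite{RV}, \cite{Sh}. Their negative moments are bounded by Kahane's inequality, so the integrals over $c$ converge as well.

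By Hurwitz's theorem, $\Phi(\mu)$ and $\B(\mu\,|\,f,g)$ do not vanish when $|\arg\mu|+\sup_\T|f|<\pi/4$ and $\sup_\T|g|<\pi/4$. The function $-\log|\Phi|$ is then positive and harmonic. The inequalities of Harnack and Jensen give
\begin{equation}\label{lower}
|\Phi(\mu)|\ge e^{-C|\mu|},\qquad|\arg\mu|\le\pi/8 .
\end{equation}

\begin{lemma}[Pinning]\label{pin}
Fix $K$ and a small $t$. As $p\to\infty$,
\begin{equation}
\mathcal R(\mu,f)\triangleq\exp\Bigl(\frac1t\sum_{n\ge1}nf_nf_{-n}\Bigr)\frac{\B(\mu\,|\,f,-f)}{\B(\mu\,|\,0,0)}\longrightarrow1,
\end{equation}
uniformly in $|\arg\mu|\le\pi/32$ and in $f$ of degree at most $K$ with $\sup_\T|f|\le\pi/32$.
\end{lemma}

\begin{proof}
We first show that $\mathcal R$ is bounded, uniformly in $p$, on the larger set where $\pi/32$ is replaced by $\pi/16$. On the lattice, integration by parts gives
\[
(\partial_{a_i}-\partial_{b_i})\log Z=(Am)_i-j_i .
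\]
Since $f$ has mean zero, the derivative of $\log Z$ along $(sf,-sf)$ is $Af\cdot m$. At the real point $(|\mu|,0)$ the vector $m$ is constant, so it is orthogonal to $Af$. By Lemma \ref{LY} and the Borel--Carath\'eodory inequality, each $m_i$ differs from that constant by at most an absolute constant. Also $\|Af\|_{\ell^1}$ is bounded uniformly in $N$. This proves the bound.

By Vitali's theorem, applied to translates in $\log\mu$, it now suffices to treat real $f$ and $\mu>0$. The Cameron--Martin formula gives
\[
\mathcal R=\E_\mu\exp\Bigl(\frac1t\sum_n|n|f_{-n}\hat x_n\Bigr),
\]
where $\E_\mu$ refers to the probability defined by the integrand of $\B(\mu\,|\,0,0)$. The exponent is centered by rotation invariance, and its exponential moments are bounded by the first part. On the lattice, the FKG inequality shows that all covariances of the $x_i$ are non-negative. The variance of the exponent is therefore at most $C\Var_\mu(c)$. It remains to show that $\Var_\mu(c)\to0$ uniformly in $\mu$.

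Let $\mathcal Z(\nu,\lambda)$ be the integral in \eqref{Bdef} at $f=g=0$, and let $m(\nu,\lambda)=\partial_\nu\log\mathcal Z=-\E_\mu c$. In the variables $-x_i-\frac12\log\lambda$, the lattice model is an even ferromagnet with a $\cosh$ potential in a positive field. We use three classical correlation inequalities, all of which pass to the limit.
\begin{itemize}
\item By the GHS inequality \cite{EMN}, which holds for even potentials whose derivative is convex on $[0,\infty)$, $m$ is concave in $\nu>0$.
\item By Griffiths' inequalities, $m-\frac12\log\lambda$ is non-negative and non-increasing in $\lambda$.
\item By the FKG inequality, $m$ is non-decreasing in $\lambda$.
\end{itemize}
By Theorem \ref{FBthm}, $m(\nu/2,0)\ge0$ for large $\nu$. Hence $m(\nu/2,\lambda)\ge\frac12\log_+\lambda$ and $m(\nu,\lambda)\le m(\nu,1)+\frac12\log_+\lambda$. Since $\log\mathcal Z(\cdot,1)$ is even and convex,
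\[
\Var_\mu(c)=\partial_\nu m\le\frac2\nu\,m(\nu,1)\le\frac2{\nu^2}\log\frac{\mathcal N(2\nu)}{\mathcal Z(0,1)}=O\Bigl(\frac{\log\nu}\nu\Bigr).\qedhere
\]
\end{proof}

\begin{lemma}[Uniqueness]\label{small}
Fix $K$. For all sufficiently small $t$, and then for all sufficiently large $p$, the elements $\U(\mu)$ and $\B(\mu)$ of $\mathcal P_K$ agree after setting $g_n=0$ for $n>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a vanishing Wronskian.} Write $\xi_k=f_{-k}$. If $f$ has only negative modes and $g=-f$, then $T_n$ reduces to the operator
\[
T_n^0=\int_{\Sigma_n}e^{-2\pi ip\bar\sigma}\,\Xi^{2t}\exp\Bigl(\sum_{k\ge1}P_{-k}\xi_k\Bigr)\exp\Bigl(\sum_{k\ge1}\frac{2t}kP_k\,\partial_{\xi_k}\Bigr)d\sigma,
\]
in which we may put $h=0$. It preserves the space $\mathcal V_l$ of polynomials of weight $l$, where $\xi_k$ has weight $k$.

Consider the non-degenerate symmetric bilinear form for which the transpose of $\xi_k$ is $-\frac{2t}k\partial_{\xi_k}$. Transposition replaces $P_k$ by $-P_{-k}$. The reflection $\sigma(x)\to\sigma(-x)$ does the same, and it preserves $\bar\sigma$ and $\Xi$. Thus $T^0(\mu)=\sum(-\varkappa)^nT_n^0$ is symmetric.

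Let $\mathbf a,\mathbf b$ be $\mathcal V_l$-valued solutions of \eqref{baxter} with $T^0$ in place of $T$. Assume that in $|\arg\mu|\le\pi/8$ they are bounded and tend to zero at infinity. Put
\[
C(\mu)=\bigl(\mathbf a(q\mu),\mathbf b(q^{-1}\mu)\bigr)-\bigl(\mathbf a(q^{-1}\mu),\mathbf b(q\mu)\bigr).
\]
By symmetry, $\mu^{-\nu}C(\mu)$ is invariant under $\mu\to q^2\mu$. It is therefore a holomorphic function of $\zeta=\mu^{1/t}\in\mathbb C\setminus\{0\}$. It is $O(|\zeta|^{-2p})$ at zero and $o(|\zeta|^{-2p})$ at infinity, so all its Laurent coefficients vanish:
\begin{equation}\label{wronsk}
C\equiv0 .
\end{equation}
Every Taylor coefficient of $\U$ and $\B$ is bounded and tends to zero in the sector. For $\B$ this follows from dominated convergence. For $\U$ it follows from \eqref{Ubound} and the finiteness of all negative moments.

\emph{Step 2: the constant term.} By \eqref{wronsk} with $l=0$, the ratio $\B(\mu\,|\,0,0)/\Phi(\mu)$ is a function of $\zeta$. It has no zeros or poles, and it tends to $1$ at $\zeta=0$. By \eqref{lower} it is entire of order at most $t<1$. A zero-free entire function of order less than $1$ is constant. Hence $\B(\mu\,|\,0,0)=\Phi(\mu)$.

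For $\mu>0$, the function $\log(\B/\Phi)$ is holomorphic in a fixed ball of $(f,g)$. It vanishes at the center and has real part at most $C(1+\mu)$. It is thus bounded on a ball of radius $1/C(1+\mu)$, and Cauchy's estimates give
\begin{equation}\label{Bbound}
\|\B(\mu)\|\le C(1+\mu)^{2K}\Phi(\mu),\qquad\mu>0 .
\end{equation}

\emph{Step 3: an invertible matrix solution.} The shift $f\to f+\phi$ multiplies $\exp(\frac1{2t}\sum nf_nf_{-n})$ by $\exp(\sum_{n\ge1}f_nP_n)$. By Lemma \ref{TQ}, the function
\[
\exp\Bigl(\frac1{2t}\sum_{n\ge1}nf_n\xi_n\Bigr)\B(\mu\,|\,f,-f)=\Phi(\mu)\exp\Bigl(-\frac1{2t}\sum_{n\ge1}nf_n\xi_n\Bigr)\mathcal R(\mu,f)
\]
therefore solves the $T^0$ equation in $\xi$, with the positive modes of $f$ as parameters. For $l\le K$, its coefficients of weight $l$ in these modes form the columns of a square matrix solution $\mathbf Q_l(\mu)$.

By Lemma \ref{pin}, $\mathbf Q_l/\Phi$ tends to an invertible diagonal matrix as $p\to\infty$. For large $p$ we conclude that
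\begin{equation}\label{inverse}
\|\mathbf Q_l(\mu)^{-1}\|\le C/|\Phi(\mu)|,\qquad|\arg\mu|\le\pi/32 .
\end{equation}

\emph{Step 4: the other coefficients.} Set $g_n=0$ for $n>0$. Then $\B(0)$ depends only on negative modes, so it equals $1$ by rotation invariance. Also $\U(0)=1$.

Use the variables $f_n$, $f_{-n}+g_{-n}$, and $\xi_n$, for $n>0$. The operator $T$ shifts only the $\xi_n$. Suppose that $\U\ne\B$. Among the monomials in the first two families, choose one of least degree whose coefficient $\mathbf d(\mu)$ in $\U-\B$ is not identically zero. Then $\mathbf d$ takes values in some $\mathcal V_l$ with $l\le K$. It vanishes at $\mu=0$, and by minimality it solves the $T^0$ equation.

Apply \eqref{wronsk} to the pairs $(\mathbf Q_l,\mathbf Q_l)$ and $(\mathbf Q_l,\mathbf d)$. It follows that $\mathbf Q_l^{-1}\mathbf d$ is invariant under $\mu\to q^2\mu$. By \eqref{inverse} and \eqref{lower}, it is an entire function of $\zeta$ of order at most $t<1/2$, and it vanishes at zero.

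By \eqref{Ubound} and \eqref{Bbound}, it is $O(\zeta^{2Kt})$ on the positive axis. The Phragm\'en--Lindel\"of theorem extends this bound to the plane. For $2Kt<1$ the function is constant, hence zero. This is a contradiction.
\end{proof}

The last lemma provides the continuation in $\gamma$. Pathwise analyticity of the chaos is not enough for this purpose, because complex chaos has polynomial tails and cannot be exponentiated.

\begin{lemma}[Analyticity]\label{analytic}
Let $\alpha/Q\le0$ be fixed. Let $\chi_+$ and $\chi_-$ range over finite-dimensional spaces of bounded continuous real functions. Then
\[
\E\exp\Bigl(-\int_\D|z|^{-\gamma\alpha}e^{\chi_+}dM_\gamma\Bigr)\qquad\text{and}\qquad\int_\R e^{-\nu c}\,\E\exp\bigl(-e^cL_\gamma^+(e^{\chi_+})-e^{-c}L^-_\gamma(e^{\chi_-})\bigr)dc
\]
are jointly real analytic in $\gamma\in(0,2)$ and $\chi_\pm$.
\end{lemma}

\begin{proof}
Where the chaos is large, a change of $\gamma$ can be compensated by rescaling the field, as observed for square subdivisions in \cite{APPS}. We carry out this rescaling by an adapted Girsanov shift, and we show that the damping factor pays for it. The notation introduced in this proof is local to it.

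\emph{Setting.} We treat both cases together. In the disc, $n=2$, $\varsigma=+$, $\Delta$ is the Dirichlet Laplacian, and $\psi=-\alpha\log|z|\le0$. On the circle, $n=1$, $\varsigma=\pm$, and $\psi=0$. Let $\beta=\sqrt{2nt}$, $Q=n/\beta+\beta/2$, and $\tau=e^{-2s}$. With a cylindrical Brownian motion $\mathsf W$, let
\[
dX_s=(8\pi\tau)^{n/4}e^{\tau\Delta}\,d\mathsf W_s,\qquad s\in\R .
\]
In the disc $X_\infty=X$. On the circle we keep the constant mode of $X_s$ equal to $c$ up to a large time $s_1$, and switch on its noise afterwards. Then $X_\infty$ is $V/\sqrt2+c$ plus an independent gaussian constant. A change of the variable $c$ removes this constant at the price of explicit analytic factors. Write $\mathbb E=\E$ in the disc, and $\mathbb E=\int dc\,e^{-\nu\beta c}\,\E$ on the circle.

Let $v_s=\Var X_s-\log(1-|z|^2)$ in the disc, and $v_s=\Var X_s$ on the circle. Given $\delta>0$, heat kernel bounds show that for $s\ge s_1$ and $s_1$ large,
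\[
0\le k\triangleq\partial_sv_s\le1+\delta,\qquad v_s\ge s-C .
\]
They also give $v_s\le s+C_\varepsilon$ at distance at least $\varepsilon\sqrt\tau$ from the boundary. Put
\[
u=\varsigma X_s+\psi-\frac{ns}\beta-\frac{\beta v_s}2,\qquad\mathsf M_s=\sum_\varsigma e^{ns}\int e^{\chi_\varsigma+\beta u}.
\]
Then $\mathsf M_s$ is a martingale that converges to the mass in the statement.

Fix real values of the parameters. For $R\ge s_1$ write $\tot{F}=\int_{s_1}^Re^{ns}\int F\,dx\,ds$. Call a family $\xi_R$ \emph{tame} if
\[
\sup_R\ \mathbb E\exp(\epsilon\,\xi_R-\mathsf M_R)<\infty\quad\text{for all small }\epsilon>0 .
\]
Sums and positive multiples of tame families are tame. On the circle, Jensen's inequality and Theorem \ref{FBthm} give $\E e^{-\mathsf M_R/2}\le Ce^{-c^2/C}$. By the Cauchy--Schwarz inequality, the following are then tame: $\mathsf M_R$, $c^2$, squared norms of fixed gaussian vectors, and $N-a\langle N\rangle$ for any $a>0$ and any continuous local martingale $N$ started at zero.

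The martingale $N=\int e^{ns}\int F\,dX_s\,dx$ has $\langle N\rangle\le C\tot{F^2}$. The same holds for the other noises below. We repeatedly use the following rule:
\begin{equation}\label{absorb}
\text{if }\ 0\le A\le E+N,\quad\langle N\rangle\le CA,\quad\text{and $E$ is tame, then $A$ is tame.}
\end{equation}
Fix $\beta<\kappa<\min(2\beta,2n/\beta)$, so that $n-\kappa Q+\kappa^2/2<0$. Let
\[
\Psi(u)=e^{\kappa u}\quad(u\le0),\qquad\Psi(u)=1+\kappa u+\kappa^2u^2/2\quad(u\ge0).
\]
This function is convex and $C^2$, and $\Psi'^2\le C\Psi$. The constants $\delta$ and $\eta$ below are small in terms of $\beta$ and $\kappa$.

\emph{Step 1: $\tot{\Psi(u)}$ is tame.} The drift of $e^{ns}F(u)$ is $e^{ns}\mathcal LF$, where
\[
\mathcal LF=nF-\frac n\beta F'+\frac k2(F''-\beta F').
\]
Let $r=(1+e^{-(\kappa-\beta)u})^{-1}$ and $F_0=r^{\beta/(\kappa-\beta)}$. Direct computation gives
\[
\mathcal LF_0=rF_0\Bigl(n-\frac{k\beta\kappa}2(1-r)\Bigr)\ge\frac1C\min(e^{\kappa u},1),\qquad\mathcal L\Psi\ge\Psi-C(1+u_+)\min(e^{\kappa u},1).
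\]
For a large constant $C_0$, the function $F=C_0F_0+2\Psi$ therefore satisfies $\mathcal LF\ge\Psi$, $F'^2\le C\Psi$, and $0\le F\le Ce^{\beta u}$. It\^o's formula gives $\tot{\Psi(u)}\le C\mathsf M_R+N$, and \eqref{absorb} applies.

\emph{Step 2: removing a little smoothing.} Let $\tilde X_s=e^{-\delta\tau\Delta}X_s$. This field solves a heat equation,
\[
d\tilde X=2\delta\tau\Delta\tilde X\,ds+(8\pi\tau)^{n/4}e^{(1-\delta)\tau\Delta}d\mathsf W .
\]
Let $Z_j=(\tau\Delta/2)^jX_s/j!$ and $Z=(1+\sum_{j\ge1}Z_j^2)^{1/2}$. Then $|\tilde X-X|\le3\delta Z$. The drift of $Z_j$ is $-2jZ_j$. Since $\sum_j(y/2)^{2j}/j!^2\le e^y$, the total variance rate of the $Z_j$ at a point is bounded. So the drift of $Z$ is at most $-2Z+C$.

Put $w=u+3\delta Z$. The drift of $e^{ns}\Psi(w)$, divided by $e^{ns}$, is at most
\[
(\mathcal L\Psi)(w)+C\delta\Psi(w)-2(w-u)\Psi'(w).
\]
For $w\le0$ we have $\mathcal L\Psi=(\kappa-\beta)(k\kappa/2-n/\beta)\Psi$, so this is at most $-\Psi(w)/C$. For $w>0$ we have $\mathcal L\Psi\le2\Psi+C$ and $2w\Psi'\ge3\Psi-C$, so it is at most $-\Psi(w)/2+C+2u\Psi'(w)$. The last two terms have a negative sum when $u$ is very negative. Otherwise their sum is at most $\Psi(w)/4+C\Psi(u)$.

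In all cases the drift is at most $-\Psi(w)/C+C\Psi(u)$. The initial value $\int\Psi(w_{s_1})$ is tame. By Step 1 and \eqref{absorb}, $\tot{\Psi(w)}$ is tame.

\emph{Step 3: the shift.} Let $\psi_s=e^{\tau\Delta}\psi$. It satisfies $\psi\le\psi_s\le0$, $\Delta\psi_s\ge0$, and $\partial_s\psi_s\le0$. Also $\psi_s\le\psi+C_\varepsilon$ for $|z|\ge\varepsilon\sqrt\tau$. Define $h$ by
\[
\partial_sh=2\delta\tau\Delta h+b,\qquad h_s=0\ \ (s\le s_1),\qquad b=C_1\sum_\varsigma(y_{\varsigma+}-y_{\varsigma-}),
\]
where
\[
Y=\tilde X-h,\qquad u_{\varsigma\pm}=\varsigma\tilde X+\psi_s-Qs\pm\eta Y,\qquad y_{\varsigma\pm}=(u_{\varsigma\pm}+1)_+ .
\]
This is a heat equation with a Lipschitz nonlinearity, so it has a unique adapted solution. Each summand of $b$ has the sign of $Y$. The maximum principle gives
\begin{equation}\label{maxpr}
\|h_s\|_\infty\le\sup_{s_1\le s'\le s}\|\tilde X_{s'}\|_\infty .
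\end{equation}

Let $\mathcal V=\sum_{\varsigma,\pm}\Psi(u_{\varsigma\pm})$, and apply It\^o's formula to $e^{ns}\int\mathcal V$. We use three facts.
\begin{itemize}
\item $n\Psi-Q\Psi'+\frac12(1+C\delta+C\eta)\Psi''\le-\Psi/C+C(u+1)_+^2$.
\item $\Psi''\ge1/C$ on $[-1,\infty)$.
\item $\partial_s\psi_s-2\delta\tau\Delta\psi_s\le0$.
\end{itemize}
After an integration by parts, the drift is at most
\begin{equation}\label{drift}
e^{ns}\int\Bigl[-\frac{\mathcal V}C+C\sum_{\varsigma,\pm}y_{\varsigma\pm}^2-\frac{\eta C_1}C\sum_\varsigma(y_{\varsigma+}-y_{\varsigma-})^2-\frac{\delta\tau}C\sum_{\varsigma,\pm}|\nabla y_{\varsigma\pm}|^2\Bigr]dx,
\end{equation}
plus, in the disc, the boundary term $4\delta\Psi'(-Qs)\int\Delta(\tilde X+\psi_s)$. We have $\kappa Q>2$ there, and $\E\|\Delta\tilde X_s\|_2^2\le Ce^{4s}$. The time integral of the boundary term is therefore gaussian with bounded mean and variance, and so it is tame.

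Let $y=\min(y_{\varsigma+},y_{\varsigma-})$. Then $y_{\varsigma+}^2+y_{\varsigma-}^2\le3y^2+2(y_{\varsigma+}-y_{\varsigma-})^2$, and the last term is absorbed in \eqref{drift} by taking $C_1$ large.

To handle $y^2$, let $\mathcal O$ be the set of points within $\varepsilon\sqrt\tau$ of the boundary or the center of the disc. On the circle let $\mathcal O$ be empty. Outside $\mathcal O$ we have $y\le(w+C_\varepsilon)_+$, so $y^2\le C_\varepsilon\Psi(w)$. Since $y$ vanishes on $\partial\D$, the Hardy and Poincar\'e inequalities give
\[
\int_{\mathcal O}y^2\le C\varepsilon^2\tau\int|\nabla y|^2+C\int_{\mathcal O^c}y^2 .
\]
For small $\varepsilon$ the gradient term is absorbed as well. Thus \eqref{drift} is at most $e^{ns}\int[-(\mathcal V+b^2)/C+C\sum_\varsigma\Psi(w)]$. By Step 2 and \eqref{absorb}, $\tot{\mathcal V+b^2}$ is tame.

\emph{Step 4: complex parameters.} Let $\zeta=(\beta',\chi')$ lie in a small complex polydisc centered at the real point $\zeta_0=(\beta,\chi)$. Define $a$ by $(1+a)Q=n/\beta'+\beta'/2$. Put $\bar h=e^{\delta\tau\Delta}h$ and $\bar Y=X_s-\bar h=e^{\delta\tau\Delta}Y$. Note that $\partial_s\bar h=e^{\delta\tau\Delta}b$. Define
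\[
m=\exp\Bigl(\chi'_\varsigma+\beta'\bigl(\varsigma X_s+\varsigma a\bar h+(1+a)\psi\bigr)-ns-\tfrac12\beta'^2v_s\Bigr),\qquad\mathsf M_s^\zeta=\sum_\varsigma e^{ns}\int m .
\]
The exponent equals
\[
\chi'_\varsigma+\beta'(1+a)(\varsigma X_s+\psi-Qs)-\beta'a\varsigma\bar Y-\tfrac12\beta'^2(v_s-s).
\]
Let $\beta''=\Re(\beta'(1+a))$. If the polydisc is small, then $\beta''\ge\kappa/2$ and
\begin{equation}\label{modulus}
\log|m|\le\beta''\bigl(\varsigma X_s+\psi-Qs+\eta|\bar Y|\bigr)+C .
\end{equation}
Jensen's inequality for the sub-Markov kernel $e^{\delta\tau\Delta}$ now gives
\[
\int\min(|m|^2,1)\le C\int\mathcal V+C\Psi(-Qs).
\]
Hence $\tot{\min(|m|^2,1)}$ is tame, uniformly in $\zeta$.

Let $\vartheta$ be a smooth compactly supported function on $\mathbb C$ with $\vartheta(m)=m$ for $|m|\le1$. We have
\[
dm=m\bigl(\varsigma\beta'dX_s+\varsigma\beta'a\,e^{\delta\tau\Delta}b\,ds-n\,ds\bigr).
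\]
So $e^{ns}\vartheta(m)$ has drift bounded by $Ce^{ns}(\min(|m|^2,1)+|e^{\delta\tau\Delta}b|^2)$, and its martingale coefficient is bounded by $Ce^{ns}\min(|m|,1)$. It follows that $|e^{nR}\int\vartheta(m_R)|$ is tame, uniformly in $\zeta$.

\emph{Step 5: conclusion.} Since $Q>\sqrt{2n}$, we can choose $\sqrt{2n}<Q_1<Q/(1+2\eta)$. The field $\tilde X_s$ has variance at most $s+C$ and is smooth at scale $e^{-s}$. A gaussian union bound gives
\begin{equation}\label{growth}
\limsup_{s\to\infty}\|\tilde X_s\|_\infty/s\le\sqrt{2n}\quad\text{a.s.}
\end{equation}
Let $T_L$ be the first time $s\ge s_1$ at which $\|\tilde X_s\|_\infty\ge Q_1s+L$. By \eqref{maxpr}, the stopped drift $b_s{\bf 1}_{s<T_L}$ is bounded and vanishes after a deterministic time.

Let $\ell=\frac12\log(1/\delta)$. Choose $R=R(L)\ge L$ exceeding that time by at least $\ell$. By \eqref{modulus} we may also assume that $|m_R|\le1$ on $\{T_L=\infty\}$. Define
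\[
N=\int_{s_1}^{T_L}(8\pi\delta\tau)^{-n/4}\langle b_s,d\mathsf W_{s+\ell}\rangle,\qquad\mathcal Z_L(\zeta)=\mathbb E\Bigl[{\bf 1}_{T_L=\infty}\exp\bigl(-\mathsf M_R^\zeta-aN-\tfrac12a^2\langle N\rangle\bigr)\Bigr].
\]
On the circle, the factor $e^{-\nu\beta c}$ in $\mathbb E$ is here evaluated at $\zeta$. Note that $\langle N\rangle\le C\tot{b^2}$.

On $\{T_L=\infty\}$, Cauchy's formula bounds $|\mathsf M_R^\zeta-\mathsf M_R|$ by $C|\zeta-\zeta_0|$ times an average of the tame variables of Step 4. Hence
\[
|\mathcal Z_L(\zeta)|\le\mathbb E\exp\bigl(C|\zeta-\zeta_0|\,\xi-\mathsf M_R\bigr),
\]
where $\xi$ is tame uniformly in $L$. The functions $\mathcal Z_L$ are therefore holomorphic and uniformly bounded in a fixed neighborhood of $\zeta_0$.

For real $\zeta$, Girsanov's theorem shows that under the density $e^{-aN-a^2\langle N\rangle/2}$ the field
\[
X'_s=X_s+a\,\bar h_{(s-\ell)\wedge T_L}
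\]
has the original law of $X_s$. On $\{T_L=\infty\}$, the variable $\mathsf M_R^\zeta$ is the regularized mass of $X'$ at the parameter $\zeta$. On the complement, \eqref{maxpr} gives $\|\tilde X'_s\|_\infty\ge(1-|a|)(Q_1s+L)$ at $s=T_L$. By \eqref{growth}, the new probability of this event tends to zero as $L\to\infty$.

Hence $\mathcal Z_L(\zeta)$ converges to the function in the statement; on the circle we use dominated convergence in $c$. Vitali's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Restrict $f$ to finitely many positive modes and $g$ to finitely many negative modes, and let $\mu>0$. The weight $W=e^{f(w)+g(\bar w)}$ is now bounded. So $\U$ and $\B$ are holomorphic near $f=g=0$ for all $\gamma<2$ and $\alpha<Q$.

Both are real analytic in $\alpha$, locally uniformly in $f,g$. This is clear for $\B$. For $\U$ we recall the argument of \cite{KRV}. Let $B_R$ be the average of $X$ on the circle $|z|=e^{-R}$. By Girsanov's formula, $\U$ is the limit as $R\to\infty$ of the entire functions
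\[
\alpha\mapsto\E\exp\Bigl(\alpha B_R-\frac{\alpha^2R}2-\mu\int_{|z|>e^{-R}}W\,dM_\gamma\Bigr).
\]
The increment from $R$ to $R+1$ is controlled by a fractional moment of the mass of an annulus. For $0<r\le1$ it is at most
\[
C\exp\Bigl(R\bigl[\tfrac12(\Im\alpha)^2-\gamma r(Q-\Re\alpha)+\tfrac12\gamma^2r^2\bigr]\Bigr).
\]
For small $r$ this is summable in a complex neighborhood of any given $\alpha<Q$.

Fix a Taylor coefficient of $\U-\B$ in $f,g$. By Lemma \ref{small} it vanishes for small $\gamma$ and very negative $\alpha$. By analyticity in $\alpha$ it vanishes for small $\gamma$ and all $\alpha<Q$. By Lemma \ref{analytic}, and since $\mathcal N$ is analytic by Theorem \ref{FBthm}, it vanishes for all $\gamma<2$ and $\alpha\le0$. Continuing once more in $\alpha$, we conclude that $\U=\B$ near $f=g=0$ for all $\gamma<2$ and $\alpha<Q$.

Let $\varphi$ be a small real trigonometric polynomial with mean zero. Let $\varphi_+$ and $\varphi_-$ be its positive and negative modes, and take $f=\gamma\varphi_+$, $g=\gamma\varphi_-$. The weight in the disc is $e^{\gamma\varphi}$. On the circle,
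\[
e^f=e^{\gamma\varphi/2}e^{\gamma(\varphi_+-\varphi_-)/2},\qquad e^g=e^{\gamma\varphi/2}e^{-\gamma(\varphi_+-\varphi_-)/2}.
\]
The second factors shift $V$ by the small imaginary function $\varphi_+-\varphi_-$. By analytic continuation of the Cameron--Martin formula, this shift can be replaced by the factor $e^{\mathcal E(\varphi)-i\omega}$.

The integral over $c$ is evaluated by
\[
\int_\R\exp(-\nu c-ae^c-be^{-c})\,dc=2(a/b)^{\nu/2}K_\nu(2\sqrt{ab}).
\]
If $\mu M_\gamma=x\widehat M_\gamma$, then \eqref{norm} gives $\lambda\,L^+_\gamma\otimes L^-_\gamma=x\,\widehat L^+_\gamma\otimes\widehat L^-_\gamma$. Together with Theorem \ref{FBthm}, this proves \eqref{laplace} for such $\varphi$.

Both sides of \eqref{laplace}, evaluated at $s\varphi$, are real analytic in $s\in\R$. This removes the smallness assumption. Adding a constant to $\varphi$ amounts to rescaling $x$. A general admissible $\varphi$ is the limit of its Fej\'er means, both uniformly and in energy. The integrand on the right of \eqref{laplace} is bounded by $\frac12\Gamma(\nu)\mathsf L_-^{-\nu}$, so we may pass to the limit.

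Finally, let $\gamma\uparrow2$ with $\gamma\alpha\le0$ fixed. By Theorem \ref{FBthm} the same majorant is bounded in $L^2$, and Theorem \ref{crit} gives the critical case. Integration against $x^{r-1}dx$ gives \eqref{mellin}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{reflection} and \ref{factor}]
By \eqref{laplace}, the function in \eqref{even} equals
\[
e^{\mathcal E(\varphi)}\int_\R e^{-\nu c}\,\E\Bigl[\cos(\omega)\exp\bigl(-\sqrt x\,(e^c\mathsf L_++e^{-c}\mathsf L_-)\bigr)\Bigr]dc .
\]
This is entire in $\nu$, because $\mathsf L_\pm$ have all negative moments. It is even by the substitution $(V,c)\to(-V,-c)$. Corollary \ref{factor} is \eqref{mellin} at $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
Apply Theorem \ref{main} with $\gamma=2$, $\alpha=0$, $\nu=2$, and $\varphi=2\log|F'|$. Together with Theorem \ref{BLthm}, this proves the first statement.

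For the second, we must show that $\int|F_r'|^4d\widehat M_2\to\int|F'|^4d\widehat M_2$ in probability. The integrals over $|z|\le\rho<1$ converge almost surely.

In the last statement of Theorem \ref{BLthm}, the field $\mathfrak h$ is symmetric and $e^{\mathfrak h}+e^{-\mathfrak h}\ge2$. Hence, for $A\subset D'$,
\[
\PP\bigl[Z^{D'}(A)>\varepsilon\bigr]\le2\,\PP\bigl[Z^D(A)>\varepsilon\bigr].
\]
For $r>\rho$ this gives
\[
\PP\Bigl[\int_{|z|>\rho}|F_r'|^4d\widehat M_2>\varepsilon\Bigr]\le2\,\PP\Bigl[\int_{|z|>\rho^2}|F'|^4d\widehat M_2>\varepsilon\Bigr].
\]
The right-hand side tends to zero as $\rho\uparrow1$, since $Z^D$ is finite.
\end{proof}

\section{Conclusion and Open Questions}
\noindent
We showed that the Laplace transform of the planar chaos, as a functional of its Dirichlet data, is an explicit transform of the chaos on the circle. This gives the primary wave functions of Liouville theory on continuous data of finite energy. It also gives the limit law of the maximum of the 2D GFF in every bounded simply connected domain. The circular chaos was introduced in \cite{FB} and \cite{O} to describe the field along a curve, and it turns out to determine the law of the maximum over the enclosed region as well.

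Several questions remain. First, \eqref{PF} is an exact reduction from two dimensions to one, but it is not an evaluation in special functions. It would be useful to have a convergent series for it when $F$ is a Schwarz--Christoffel map. Second, the boundary data that are typical for the Liouville Hamiltonian have infinite energy, and we do not know how to interpret the right-hand side of \eqref{laplace} for them directly. Third, the classical B\"acklund transformation also exists for the sinh-Gordon and Toda equations. It is natural to ask whether \eqref{laplace} has analogues in those theories and in multiply connected domains.

\end{document}
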